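\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\def\R{\mathbb R}
\def\om{\omega}
\def\tO{\widetilde O}
\def\sv{\mathsf v}
\def\sw{\mathsf w}
\def\sk{\mathsf c}
\DeclareMathOperator{\supp}{supp}

\title{Smooth response on open sets of partially hyperbolic diffeomorphisms near Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a mixing volume-preserving Anosov flow in dimension three whose Anosov splitting is not smooth, for instance the geodesic flow of any closed surface of non-constant negative curvature. We show that every diffeomorphism near its time-one map has a unique physical measure, which mixes at a uniform exponential rate. For every $k$, this measure and the asymptotic variance are $C^k$ functions of the diffeomorphism on a whole neighbourhood of the time-one map, and Ruelle's formula holds at every point of that neighbourhood. The perturbations need not preserve a volume or a fibration, and they need not be isometric along the center.
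\end{abstract}

\section{Introduction}
Let $(f_\epsilon)$ be a smooth family of diffeomorphisms of a closed manifold $M$, each with a unique physical measure $\mu_\epsilon$. Response theory asks how the averages $\mu_\epsilon(\varphi)$ of smooth observables vary with $\epsilon$. One speaks of
\begin{itemize}
\item \emph{statistical stability} when they are continuous;
\item \emph{linear response} when they are differentiable;
\item \emph{response of order $k$} when they are of class $C^k$.
\end{itemize}
Uniformly hyperbolic maps and flows have response of all orders \cite{Ru,GL,BL}. Beyond that class linear response can fail, see the survey \cite{Ba}.

The basic positive result in partial hyperbolicity is due to Dolgopyat \cite{Do}. It gives differentiability at $\epsilon=0$ when $f_0$ is a rapidly mixing element of an abelian Anosov action. Its main example is the time-one map of the geodesic flow of a negatively curved surface. The proof uses that $f_0$ is isometric along the center. A typical perturbation destroys this property, so the theorem says nothing about differentiability at nearby maps.

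In this paper we treat all nearby maps. Our standing assumption is the following.
\begin{itemize}
\item[(H)] $g^t$ is a topologically mixing $C^\infty$ Anosov flow on a closed connected $3$-manifold $M$. It preserves a smooth volume $m$, and its Anosov splitting is not $C^\infty$.
\end{itemize}
For every $k$ we find a neighbourhood of $g=g^1$ in $\mathrm{Diff}^\infty(M)$ on which:
\begin{itemize}
\item every $f$ has a unique $u$-Gibbs measure $\mu_f$, which is physical and exponentially mixing, with constants independent of $f$ (Theorem \ref{T1});
\item $\mu_f$ has response of order $k$, and its derivative is given by Ruelle's formula (Theorem \ref{T2});
\item the Green--Kubo variance of a smooth observable is $C^k$ in $f$ (Theorem \ref{T3}).
\end{itemize}
Assumption (H) holds for the geodesic flow of every closed surface of non-constant negative curvature. The mixing volume-preserving flows that it leaves out are the essentially algebraic ones classified by Ghys \cite{Gh}. They include the geodesic flows of constant curvature, \emph{which our proof does not cover}.

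The three theorems follow from one estimate, Proposition \ref{HF}: an observable oscillating at frequency $\lambda$ along the center loses a factor $\lambda^{-\kappa}$ in time $K\log\lambda$. The constants $\kappa$ and $K$ must be independent of $f$, because the gain has to beat the center exponents. For a contact flow the gain comes from the twisting of $E^s\oplus E^u$. After a perturbation this twisting changes slightly from each scale to the next, and nothing prevents the changes from cancelling it at the scale relevant to $\lambda$.

We therefore argue by contradiction. Without a gain, the slope of $E^s\oplus E^u$ along strong leaves would be approximately additive on large sets. The non-smoothness of the weak foliations then produces many linear maps that preserve this additive structure, which forces the slope to be linear. A linear slope cannot change from scale to scale, so the twisting survives after all.

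\subsection{Comparison with earlier work}
\subsubsection{Response}
Our starting point is the work of Dragi\v cevi\'c and Hafouta \cite{DH}. They prove linear response and differentiability of the asymptotic moments for partially hyperbolic skew products outside the scope of \cite{Do}, allowing the base map to vary. There, as in \cite{DS,AB}, the perturbation must remain a skew product, and the fiber dynamics is hyperbolic, expanding or contracting. Zhang \cite{Zh} obtained higher order response on open sets of non-invertible maps of $\mathbb T^2$, which have no stable direction. He also showed that linear response can fail for an exponentially mixing partially hyperbolic diffeomorphism of $\mathbb T^3$. We know of no earlier open set of partially hyperbolic diffeomorphisms, not uniformly hyperbolic, on which linear response was established.

\subsubsection{Mixing and physical measures}
The closest result is that of Tsujii and Zhang \cite{TZ2}. They prove exponential convergence to a unique $u$-Gibbs measure near the time-one map of a \emph{generic} volume-preserving Anosov flow in dimension three. They rely on the non-integrability condition of \cite{Ts}, which excludes all contact flows \cite[Remark 2.14]{Ts}, and so all geodesic flows. Theorem \ref{T1} replaces genericity by (H). The main theorems of \cite{TZ2} do not address response. For geodesic flows, \cite{Do} gives a unique physical measure along generic one-parameter families.

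Several of our tools are borrowed. Templates, and their use in the non-contact case, come from \cite{Ts,TZ1}. Our extended template is a perturbed form of the obstruction to smoothness of the weak foliations studied by Hurder and Katok \cite{HK}. Dyatlov and Zahl \cite{DZ} related spectral gaps to additive energy. Lemma \ref{ring} adapts sum-product arguments of Bourgain \cite{Bo} and of He and de Saxc\'e \cite{HS}. The main new step is Lemma \ref{key}.

\subsection{Organization of the paper}
Sections \ref{SS}, \ref{LR} and \ref{Var} deduce Theorems \ref{T1}, \ref{T2} and \ref{T3} from Proposition \ref{HF}. Section \ref{Reg} describes the splitting at small scales, and Section \ref{Main} proves the proposition. Section \ref{Ex} contains examples.

\section{Statistical stability}\label{SS}
A \emph{neighbourhood} always means a neighbourhood of $g$ in $\mathrm{Diff}^\infty(M)$. We normalize $m(M)=1$. We fix a metric in which the generator of the flow has constant length and $g$ expands $E^u$ and contracts $E^s$. We scale it so that balls of radius $100$ lie in small foliation charts.

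Every $f$ near $g$ has an invariant splitting $E^u\oplus E^s\oplus E^c$. We write $\Lambda^*_n=\|Df^n|E^*\|$ and $\Lambda^*=\Lambda_1^*$. By \cite{HPS,PSW}, for all $\delta>0$ and $r\in\mathbb N$ the following hold on some neighbourhood, with uniform constants.
\begin{itemize}
\item[(S1)] $\Lambda^c$ and the Jacobian of $f$ lie in $[e^{-\delta},e^{\delta}]$. Hence $|\log(\Lambda_n^u\Lambda_n^s)|\le C+2\delta|n|$.
\item[(S2)] There are invariant foliations $W^u,W^s,W^c,W^{cu},W^{cs}$ with $C^r$ leaves. The foliation $W^u$ is $C^r$ inside each $cu$-leaf, and $W^s$ is $C^r$ inside each $cs$-leaf.
\item[(S3)] Their tangent bundles and local holonomies are $(1-\delta)$-H\"older and depend continuously on $f$.
\end{itemize}
By \emph{interpolation} we mean the inequality $\|h\|_{C^j}\le C\|h\|_\infty^{1-j/r}\|h\|_{C^r}^{j/r}$.

The \emph{affine measure} on $W^u(p)$ has density
\[
J(p,q)=\prod_{j\ge1}\Lambda^u(f^{-j}p)/\Lambda^u(f^{-j}q)
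\]
with respect to arclength $dq$. A primitive of this density is an \emph{affine parameter}. A \emph{standard measure} is the normalized affine measure on an unstable arc of length between $1$ and $2$. Its images under $f$ are convex combinations of standard measures. A \emph{$u$-Gibbs measure} is an invariant probability with absolutely continuous conditionals on unstable leaves. These conditionals are then the affine measures.

\begin{maintheorem}\label{T1}
Assume (H). There are a neighbourhood $\mathcal U$ and $C,c>0$ such that every $f\in\mathcal U$ has a unique $u$-Gibbs measure $\mu_f$, and
\begin{equation}\label{equi}
|\nu(\varphi\circ f^n)-\mu_f(\varphi)|\le Ce^{-cn}\|\varphi\|_{C^{1/4}}
\end{equation}
for all standard measures $\nu$. The basin of $\mu_f$ has full volume, and $f\mapsto\mu_f$ is continuous. For $\mu=m$ and for $\mu=\mu_f$,
\begin{equation}\label{mix}
|\mu(\psi\cdot\varphi\circ f^n)-\mu(\psi)\mu_f(\varphi)|\le Ce^{-cn}\|\varphi\|_{C^{1/4}}\|\psi\|_{C^{1/4}}.
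\end{equation}
\end{maintheorem}

We call $\varphi$ \emph{$(\lambda,r)$-oscillating} if $\|\varphi\|_\infty\le\lambda$ and, on every unit center arc $I$,
\[
\|\varphi\|_{C^r(I)}\le\lambda^{r+1},\qquad \Big|\int_I\varphi\chi\Big|\le\lambda^{1-r}\|\chi\|_{C^r}\quad\text{for all }\chi\in C_c^r(I).
\]
The following estimate is proved in Section \ref{Main}.

\begin{proposition}\label{HF}
Let $0<\alpha\le1/2$ and $B\ge1$. There are $K,r,\kappa,\lambda_0>0$ and a neighbourhood on which the following holds. If $\lambda\ge\lambda_0$, if $\|\varphi\|_{C^\alpha},\|\psi\|_{C^\alpha}\le\lambda^B$, and if $\varphi$ is $(\lambda,r)$-oscillating, then
\[
\Big|\int\psi\cdot\varphi\circ f^n\,dm\Big|\le\lambda^{-\kappa}\|\varphi\|_2\|\psi\|_2+\lambda^{-B},\qquad n=\lceil K\log\lambda\rceil .
\]
\end{proposition}

\subsection{A priori bounds}
Fix a narrow strictly invariant cone field around the unstable bundle of $g$. A \emph{cone curve} is a curve of bounded length tangent to this cone field, parametrized with speed bounded below.

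\begin{lemma}\label{fam}
Given $r$ and $\delta$, the following holds on some neighbourhood. Let $f_b$, $\Xi_b$ and $\rho_b$ be smooth families of maps, of cone curves and of compactly supported densities, with $b$ in a ball of $\R^d$. For $0\le j\le n$, the function
\[
b\mapsto\int\psi(f_b^j\Xi_b(x))\,\varphi(f_b^n\Xi_b(x))\,\rho_b(x)\,dx
\]
has $C^r$ norm at most $Ce^{\delta n}\|\psi\|_{C^r}\|\varphi\|_{C^r}$. The constant $C$ depends on the families only through their $C^{r+2}$ norms. If $f_b=f$ and the curves lie in one $cu$-leaf, only the derivatives of $\varphi,\psi$ along $cu$-leaves are needed.
\end{lemma}
\begin{proof}
We may assume that $\eta=\delta/r$ is small, and we arrange that $\Lambda^c\le e^{\eta/2}$. Let $\mathcal S_l=\{(f_b^l\Xi_b(x),e^{\eta l}b)\}\subset M\times\R^d$. Then $\mathcal S_{l+1}$ is the image of $\mathcal S_l$ under
\[
(p,\beta)\mapsto(f_{e^{-\eta l}\beta}(p),e^\eta\beta).
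\]
These maps have uniformly bounded derivatives. They preserve $E^{cs}\times0$ and expand it at rate at most $e^{\eta/2}$, while they expand the quotient at rate at least $e^\eta$. Also, $\mathcal S_0$ is transverse to $E^{cs}\times 0$.

The usual graph transform estimates therefore apply. On balls of fixed size, $\mathcal S_n$ is a $C^{r+1}$-bounded graph over $(X,\beta)$, where $X$ is a coordinate in the unstable direction. The derivatives of the inverse maps $\mathcal S_n\to\mathcal S_l$ up to order $r+1$ are exponentially small in $n-l$. In particular $\log|\partial x/\partial X|$ has bounded derivatives up to order $r$.

Insert a partition of unity at time $n$ and change variables from $x$ to $X$. The $\beta$-derivatives of each term are at most $C\|\psi\|_{C^r}\|\varphi\|_{C^r}$ times the length of the corresponding $x$-interval. These lengths have bounded sum. Returning from $\beta$ to $b$ costs $e^{r\eta n}$.
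\end{proof}

Fix a smooth even probability density $k_0$ supported in $(-1,1)$. With $d^u$ the distance along unstable leaves, put
\[
A\varphi(p)=\int_{W^u(p)}\varphi(q)\,k_0(d^u(p,q))\,J(p,q)\,dq,\qquad Q_n\varphi=A(\varphi\circ f^n).
\]
The conditional densities of $m$ on unstable leaves are uniformly H\"older. Hence the adjoint $A^*$ is uniformly bounded on $L^2(m)$, and from $C^{1/2}$ to $C^\alpha$ for some fixed $\alpha\in(0,1/2]$.

Let $|\varphi|_r$ be the $C^r$ norm along $cu$-leaves. Let $|\varphi|_{-r}$ be the supremum of $|\int\varphi\chi|$ over unit discs in $cu$-leaves and compactly supported $\chi$ with $\|\chi\|_{C^r}\le1$.

\begin{lemma}\label{apriori}
There is $c_0>0$ such that, given $r$ and $\delta$, the following hold on some neighbourhood.
\begin{itemize}
\item[(a)] $|Q_n\varphi|_r\le Ce^{\delta n}|\varphi|_r$.
\item[(b)] $|Q_n\varphi|_{-r}\le Ce^{\delta n}|\varphi|_{-r}$. The same bound holds for $|\int_I\chi\,Q_n\varphi|$ if $I$ is a unit center arc and $\chi\in C^r_c(I)$ has norm one.
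\item[(c)] $\|Q_n\varphi\|_{C^{\beta-\delta}}\le Ce^{\delta n}|\varphi|_1+Ce^{-c_0n}\|\varphi\|_{C^\beta}$ for $1/2\le\beta\le 0.9$. For $f=g$ the factor $e^{\delta n}$ can be omitted.
\item[(d)] If $\nu$ is a standard measure or one of the measures $\varphi\mapsto A\varphi(p)$, then
\[
|\nu((A\varphi-\varphi)\circ f^n)|\le Ce^{-c_0n}\|\varphi\|_\infty.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Below, $\eta>0$ can be made arbitrarily small by shrinking the neighbourhood. Part (a) follows from Lemma \ref{fam}.

(b) In both cases, moving $A$ onto $\chi$ gives a $C^r$-bounded test function of bounded support on a $cu$-leaf. Along $cu$-leaves, the derivatives of $f^{-n}$ and of its log-Jacobian up to order $r$ are $O(e^{\eta n})$. Change variables by $f^n$ and cut into discs of radius $e^{-\eta n}$, on which the Jacobian has bounded distortion. The $C^r$ norms of the resulting test functions add up to $O(e^{C_r\eta n})$.

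(c) By (a), it suffices to compare the values at two points of a stable leaf at distance $d$. The bound is trivial if $d\ge e^{-\delta n}$. Otherwise, cut the $n$-th images of the two unstable arcs by a partition of unity on $M$, and match the pieces by $cs$-holonomy. The positions and the normalized weights of matched pieces differ by $O(e^{\eta n}d^{1-\eta})$. The $cu$-plaques containing them are $O(e^{-2c_0n}d^{1-\eta})$-close. Projecting one piece to the plaque of the other produces the second term in (c). Comparing the two curves inside this plaque produces the first. For $g$, center distances are preserved and the ratio of the unstable Jacobians at two points of one orbit telescopes, so no growth occurs.

(d) With respect to an affine measure, $\int\rho\,A\varphi=\int(k_0*\rho)\varphi$, where the convolution is in arclength. The density $\rho$ of $f^n_*\nu$ satisfies $\|k_0*\rho-\rho\|_{L^1}\le Ce^{-c_0n}$.
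\end{proof}

\subsection{Exponential convergence}
\begin{lemma}\label{smooth}
There are $K_1,C$ and a neighbourhood on which the following holds. If $\tau\ge2$, $\|\varphi\|_\infty\le1$ and $\|\varphi\|_{C^1}\le\tau$, then $\|Q_n\varphi\|_{C^{1/4}}\le C\tau^{1/8}$ for $n=\lceil K_1\log\tau\rceil$.
\end{lemma}
\begin{proof}
Take $K,r,\kappa$ from Proposition \ref{HF}, with $\alpha$ as above and $B=400$. Let $L=\lceil 500/\kappa\rceil+1$. Choose $K_1$ large in terms of $KL$ and $c_0$, and then $\delta$ small. We may assume that $\tau$ is large. We may also assume that $\varphi$ is supported in a chart in which the $cu$-plaques are graphs over a coordinate plane.

Convolve $\varphi$ along the plaques, at dyadic scales, with a compactly supported kernel whose moments of orders $1,\dots,r$ vanish. This gives
\[
\varphi=\varphi_\flat+\sum_\lambda\varphi_\lambda+\varphi_\sharp,
\]
with $\lambda$ dyadic in $[\tau^{1/10},\tau^5]$. All terms have $C^{0.9}$ norm $O(\tau)$, and
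\[
|\varphi_\flat|_1\le C\tau^{1/10},\qquad\|\varphi_\sharp\|_\infty\le C\tau^{-4},\qquad|\varphi_\lambda|_j\le C\lambda^j\quad(j=-r,0,1,r).
\]

Fix $\lambda$. Put $n'=\lceil K\log\lambda\rceil$, $\phi_0=\varphi_\lambda$ and $\phi_{j+1}=Q_{n'}\phi_j$. By Lemma \ref{apriori}(a)--(c), for $1\le j\le L$ the function $\phi_j$ is $(\lambda,r)$-oscillating and $\|\phi_j\|_{C^{1/2}}\le\lambda^{11}$. Since $\|\phi_{j+1}\|_2^2=\int A^*\phi_{j+1}\cdot\phi_j\circ f^{n'}dm$, Proposition \ref{HF} gives
\[
\|\phi_{j+1}\|_2\le C\lambda^{-\kappa}\|\phi_j\|_2+\lambda^{-200}\qquad(1\le j<L).
\]
Thus $\|\phi_L\|_2\le C\lambda^{-200}$. The H\"older bound gives $\|\phi_L\|_\infty^8\le C\lambda^{66}\|\phi_L\|_2^2$, so $\|\phi_L\|_\infty\le\lambda^{-40}\le\tau^{-4}$. By Lemma \ref{apriori}(d),
\[
Q_n\varphi_\lambda=Q_{n-Ln'}\phi_L+O(e^{-c_0n/2})=O(\tau^{-4}).
\]

Hence $Q_n(\varphi-\varphi_\flat)$ has supremum $O(\tau^{-3})$. Its $C^{1/2}$ norm is $O(\tau^2)$ by Lemma \ref{apriori}(c), so its $C^{1/4}$ norm is bounded. The same estimate (c) gives $\|Q_n\varphi_\flat\|_{C^{1/2}}\le C\tau^{1/8}$.
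\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $a_n$ be the supremum of $|(\nu-\nu')(\varphi\circ f^n)|$ over standard $\nu,\nu'$ and $\|\varphi\|_{C^{1/4}}\le1$. Put $a_n=2$ for $n<0$. By mollification, write $\varphi=\varphi_0+\sum_{j>j_0}\varphi_j$ with
\[
\|\varphi_0\|_{C^1}\le C2^{j_0},\qquad \|\varphi_j\|_\infty\le C2^{-j/4},\qquad\|\varphi_j\|_{C^1}\le C2^{3j/4}.
\]
Lemma \ref{smooth} gives $\|Q_{l_j}\varphi_j\|_{C^{1/4}}\le C_12^{-j/8}$, where $l_j=\lceil K_1\log2^j\rceil$. Choose $j_0$ so that $C_1\sum_{j>j_0}2^{-j/8}\le1/4$.

The flow is mixing for $m$, so its unstable arcs equidistribute uniformly. Thus for $f=g$ we have $\|Q_N(\varphi_0-m(\varphi_0))\|_\infty\to0$ as $N\to\infty$, uniformly in $\varphi$. By Lemma \ref{apriori}(c) and interpolation, the $C^{1/4}$ norm is at most $1/8$ for some $N$. For this $N$, the operator $Q_N\colon C^1\to C^0$ is continuous in $f$, and it is uniformly bounded into $C^{1/2}$. So the $C^{1/4}$ norm is at most $1/4$ on a neighbourhood. Lemma \ref{apriori}(d) now gives, for some $c_1>0$,
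\[
a_n\le\tfrac14a_{n-N}+C_1\sum_{j>j_0}2^{-j/8}a_{n-l_j}+Ce^{-c_1n}.
\]
Choose $0<c\le c_1$ with $\frac14e^{cN}+C_1\sum_{j>j_0}2^{-j/8}e^{cl_j}\le\frac34$. Induction gives $a_n\le Ce^{-cn}$.

The convex hulls of the sets $\{\nu(\varphi\circ f^n):\nu\text{ standard}\}$ decrease with $n$. They therefore shrink to a point $\mu_f(\varphi)$, which proves \eqref{equi}. Continuity in $f$ follows from the uniformity of the constants.

Now let $\mu$ be $m$ or any $u$-Gibbs measure. Then $\psi\mu$ is an average of H\"older densities on unstable arcs. After $n/2$ iterations these are exponentially close to combinations of standard measures. This gives \eqref{mix} with a smaller $c$, and shows that every $u$-Gibbs measure equals $\mu_f$. Finally, the empirical measures of $m$-almost every point accumulate only on $u$-Gibbs measures \cite[Section 11.2]{BDV}. So $\mu_f$ is $u$-Gibbs and its basin has full volume.
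\end{proof}

\section{Linear response}\label{LR}
\begin{maintheorem}\label{T2}
Assume (H) and let $k\ge1$. There is a neighbourhood $\mathcal U_k$ with the following property. For every smooth family $(f_\epsilon)$ in $\mathcal U_k$, with finitely many parameters, and every $\varphi\in C^{k+1}(M)$, the function $\epsilon\mapsto\mu_{f_\epsilon}(\varphi)$ is of class $C^k$. For a one-parameter family through any $f_0\in\mathcal U_k$,
\begin{equation}\label{ruelle}
\frac d{d\epsilon}\Big|_{\epsilon=0}\mu_{f_\epsilon}(\varphi)=\sum_{j\ge0}\int V(\varphi\circ f_0^j)\,d\mu_{f_0},\qquad V=\partial_\epsilon f_\epsilon|_{\epsilon=0}\circ f_0^{-1},
\end{equation}
and the terms of the series decay exponentially.
\end{maintheorem}
\begin{proof}
Let $F_n(\epsilon)=\int\varphi\circ f_\epsilon^n\,dm$. The volume is an average of smooth densities on cone curves. So Lemma \ref{fam} gives $\|F_n\|_{C^{k+1}}\le Ce^{\delta n}$ on compact parameter sets. By \eqref{mix}, $\|F_{n+1}-F_n\|_\infty\le Ce^{-cn}$. By interpolation,
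\[
\|F_{n+1}-F_n\|_{C^k}\le Ce^{-(c-k\delta)n/(k+1)}.
\]
The rate $c$ does not change when the neighbourhood shrinks, so we may take $\delta<c/k$. Then $F_n$ converges in $C^k$, and its limit is $\mu_{f_\epsilon}(\varphi)$.

To prove \eqref{ruelle}, write $f=f_0$. We have
\[
F_n'(0)=\sum_{j<n}\int V(\varphi\circ f^j)\,d(f_*^{n-j}m).
\]
By dominated convergence, it suffices to show that the $j$-th term is exponentially small in $j$, uniformly in $n$.

First let $\nu$ be a smooth density on a cone curve, both with uniform bounds. After $j/2$ steps, the unit pieces of the curve are exponentially $C^3$-close to unstable arcs. By Lemma \ref{fam} with $r=1$, replacing them by these arcs causes an exponentially small error. Theorem \ref{T1} then gives
\begin{equation}\label{cone}
|\nu(\varphi\circ f^j)-\nu(1)\mu_f(\varphi)|\le Ce^{-c'j},
\end{equation}
with $c'>0$ independent of small $\delta$.

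The measures $f^l_*m$ are averages of such measures $\nu$, uniformly in $l$. For small $|\epsilon|$ put $G(\epsilon)=\nu(\varphi\circ f^j\circ f_\epsilon\circ f^{-1})$. By \eqref{cone}, applied to the image of $\nu$ under $f_\epsilon\circ f^{-1}$, the function $G$ is within $Ce^{-c'j}$ of a constant. By Lemma \ref{fam}, $\|G\|_{C^2}\le Ce^{\delta j}$. Hence
\[
|\nu(V(\varphi\circ f^j))|=|G'(0)|\le Ce^{-(c'-\delta)j/2}.\qedhere
\]
\end{proof}

\section{Differentiability of the asymptotic variance}\label{Var}
Put $C_n(f)=\mu_f(\varphi\cdot\varphi\circ f^n)-\mu_f(\varphi)^2$. By \eqref{mix}, the asymptotic variance of the Birkhoff sums of $\varphi$ exists and equals $\Sigma_f^2=C_0(f)+2\sum_{n\ge1}C_n(f)$.

\begin{maintheorem}\label{T3}
Assume (H) and let $k\ge1$. There is a neighbourhood in which $\epsilon\mapsto\Sigma^2_{f_\epsilon}$ is of class $C^k$ for every smooth family and every $\varphi\in C^{k+2}(M)$.
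\end{maintheorem}
\begin{proof}
Let $F_{l,n}(\epsilon)=\int\varphi\circ f_\epsilon^l\cdot\varphi\circ f_\epsilon^{l+n}\,dm$. Its $C^{k+2}$ norm is $O(e^{\delta(l+n)})$ by Lemma \ref{fam}. The H\"older norm of $\varphi\cdot\varphi\circ f_\epsilon^n$ grows at most exponentially in $n$. So \eqref{mix} gives $\|F_{l+1,n}-F_{l,n}\|_\infty\le Ce^{-cl/2}$ for $l\ge C_2n$, with $C_2$ independent of $\delta$.

Interpolate and sum over these $l$. Together with Theorem \ref{T2}, this bounds the $C^{k+1}$ norm of $\epsilon\mapsto C_n(f_\epsilon)$ by $Ce^{(C_2+1)\delta n}$. Its supremum is $O(e^{-cn})$. For small $\delta$, a second interpolation shows that the series converges in $C^k$.
\end{proof}

\section{Regularity of the splitting along strong leaves}\label{Reg}
Proposition \ref{HF} will be proved by contradiction. In this section and the next we therefore work with sequences $f=f_i\to g$ in $C^\infty$ and $\lambda=\lambda_i\to\infty$. We omit the index and pass to subsequences freely.

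We write $a\lesssim b$, or $a=\tO(b)$, if $|a|\le\lambda^{o(1)}b$ uniformly in the points and sets involved. We write $a\approx b$ if $a\lesssim b\lesssim a$. A subset of an arc is \emph{large} if its relative length is $\gtrsim1$, and the same word is used for subsets of finite sets.

If a statement holds for every fixed $\theta>0$ and all large $i$, then it holds along some sequence $\theta_i\to0$. We call this \emph{letting $\theta\to0$ slowly}. In particular, (S1)--(S3) hold with $\delta\to0$, $r\to\infty$ and constants $\lesssim1$. Over $O(\log\lambda)$ iterates, the Jacobian, $\Lambda_n^c$ and $\Lambda_n^u\Lambda_n^s$ are then all $\approx1$.

We call a function \emph{$u$-regular} if, for all $\delta,r$ and large $i$, it is uniformly $(1-\delta)$-H\"older and uniformly $C^r$ along $cu$-leaves. Such a function varies by $\tO(d)$ over a distance $d\ge\lambda^{-C}$. By interpolation, its derivatives along $cu$-leaves are $u$-regular too. We define \emph{$s$-regular} functions symmetrically. The bundles $E^u,E^{cu}$ are $u$-regular, and $E^s,E^{cs}$ are $s$-regular.

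\subsection{Templates}
We use uniformly smooth local coordinates $(X,Y,Z)$ whose axes are close to $E^u,E^s,E^c$. They are \emph{centered at $p$} if $p$ is the origin and the axes are tangent to these bundles at $p$. Define slopes $\sv,\sw$ by
\[
E^s\oplus E^u=\ker(dZ-\sv\,dX-\sw\,dY).
\]
The planes that contain a tangent line of a given unstable leaf form a smooth surface, with chart $F^u=(X,\sw)$. The map $f$ acts smoothly on these surfaces, and $E^s\oplus E^u$ traces an invariant H\"older curve in each of them. Let $D^u$ be the derivative of this action at the points of these curves. It is a lower triangular cocycle with diagonal $(\Lambda^u,\Lambda^c/\Lambda^s)$, up to signs and bounded coboundaries. Over stable leaves we likewise have $F^s=(Y,\sv)$ and a cocycle $D^s$.

We need to extend $F^s$ by one coordinate. If $x$ is an affine parameter on an unstable leaf, put
\[
\sk=\frac d{dX}\log\Big|\frac{dX}{dx}\Big|.
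\]
Differentiating the product defining $J$ expresses $\sk$ through a series $\sum_j(h/\Lambda_j^u)\circ f^{-j}$, with $h$ $u$-regular. Hence $\sk$ is $u$-regular, by (S1).

Coordinates are \emph{adapted} to a $cs$-plaque $L$ if three conditions hold: $L=\{X=0\}$; the stable leaves in $L$ are the lines $Z=\mathrm{const}$; and, along them, $dX$ is invariant under the stable holonomy of the cocycle $Df$ on $TM/E^{cs}\cong E^u$. The last condition is arranged by multiplying $X$ by a smooth function on $L$. Adapted coordinates can be centered at any point of $L$.

Two adapted systems are related by $\hat X=\beta(Z)X+\beta_1X^2$ and $\hat Z=\zeta(Z)+\beta_2X$, with smooth coefficients. So on $L$,
\begin{equation}\label{change}
\hat\sv=(\zeta'\sv+\beta_2)/\beta,\qquad \hat\sk=\sk/\beta+2(\beta'\sv+\beta_1)/\beta^2 .
\end{equation}
Since $f$ preserves adaptedness, $F^+=(Y,\sv,\sk)$ is a chart on a three-dimensional space over each stable leaf, and $f$ acts smoothly on these spaces. The derivative $D^+$ is lower triangular with diagonal $(\Lambda^s,\Lambda^c/\Lambda^u,1/\Lambda^u)$.

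By (S1), the $n$-th iterates of $D^u,D^s,D^+$ are conformal up to a factor $Ce^{C\delta|n|}$. We can therefore linearize. For $q\in W^u(p)$ at distance $d\le10$, and $(F,D)=(F^u,D^u)$, put
\begin{equation}\label{lim}
\gamma_p(q)=\lim_{n\to\infty}D^n_{f^{-n}p}\big(F(f^{-n}q)-F(f^{-n}p)\big),\qquad H_{q\to p}=\lim_{n\to\infty}D^n_{f^{-n}p}(D^n_{f^{-n}q})^{-1}.
\end{equation}
With $\Lambda=\Lambda_n^u(f^{-n}p)$, consecutive terms differ by $O(e^{C\delta n}\Lambda(d/\Lambda)^{2-2\delta})$ in the first limit and by $O(e^{C\delta n}(d/\Lambda)^{1-\delta})$ in the second. So the limits exist, they are continuous in $(f,p,q)$, and
\begin{equation}\label{lin}
\begin{gathered}
\gamma_p(q)=F(q)-F(p)+O(d^{2-2\delta}),\qquad H_{q\to p}=I+O(d^{1-\delta}),\\
\gamma_{fp}\circ f=D_p\gamma_p,\qquad\gamma_p=\gamma_p(q)+H_{q\to p}\gamma_q .
\end{gathered}
\end{equation}
We call $\gamma^u=\gamma$ the \emph{unstable template}. Its first coordinate is an affine parameter, so we may view it as a graph. The matrices $H_{q\to p}$ are lower triangular. Using forward iterates, they are also defined for $q\in W^s(p)$, with the same bound.

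Applying the construction to $f^{-1}$ with $F^s$ and $F^+$ gives the \emph{stable template} $\gamma^s$ and the \emph{extended stable template} $\gamma^+$. The first two coordinates of $\gamma^+$ form $\gamma^s$. There is symmetrically an extended unstable template. Below, $H$ always refers to $D^u$.

In coordinates centered at $p$, we pair values of $\gamma_p^u$ with values of $\gamma_p^s$ by
\begin{equation}\label{pair}
\langle(x,w),(y,v)\rangle=xv-yw .
\end{equation}
This is the differential of the contact form $dZ-\sv\,dX-\sw\,dY$ on the space of all planes, evaluated on tangent vectors to our two Legendrian surfaces. Diffeomorphisms lift to contact transformations. Hence $((D^u)^n,(D^s)^n)$ multiplies the pairing by a factor comparable in size to $\Lambda_n^c\approx1$.

\subsection{Small rectangles}
For $q\in W^u(p)$ and $p'\in W^s(p)$ near $p$, put
\[
q'=W^u(p')\cap W^{cs}(q),\qquad q''=W^s(q')\cap W^c(q).
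\]

\begin{lemma}\label{rect}
Let $d(p,q)\le a$ and $d(p,p')\le b$, where $a,b\in[\lambda^{-C},1]$.
\begin{itemize}
\item[(a)] We have $d(q,q'')\lesssim ab$. If $G$ is a smooth function of $u$-regular and $s$-regular functions, then $G(q')-G(p')-G(q)+G(p)=\tO(ab)$.
\item[(b)] $\gamma^u_{p'}(q')=H_{p\to p'}\gamma_p^u(q)+\tO(a^{3/2})$.
\end{itemize}
Now let $a,b\approx\sigma$, a fixed negative power of $\lambda$. Use coordinates centered at $p$, and put $x=X(q)$ and $y=Y(p')$.
\begin{itemize}
\item[(c)] $\Delta:=Z(q'')-Z(q)=x\,\sv(p')-y\,\sw(q)+\tO(\sigma^3)$.
\item[(d)] $P:=H_{p'\to p}H_{q'\to p'}H_{q''\to q'}=H_{q\to p}+\tO(\sigma^2)$.
\item[(e)] If the coordinates are adapted to $W^{cs}(p)$, the upper left entry of $P$ satisfies
\[
\log P_{11}=-x\,\sk(p')+b_0+b_1y+b_2\sv(p')+\tO(\sigma^{5/2}),
\]
where $b_0,b_1,b_2=\tO(\sigma)$ do not depend on $p'$.
\end{itemize}
\end{lemma}
\begin{proof}
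(a) Points at equal arclength on the two unstable sides are $\tO(b)$ apart, and so are the tangent vectors at these points. The same holds on the stable sides with $\tO(a)$. Add the five displacements around the rectangle, whose sum is zero. By transversality of the three bundles, $d(q,q'')$ and the differences between the lengths of opposite sides are $\tO(ab)$. For $u$-regular $G$, the claim now follows by integrating its derivative along the two unstable sides. For $s$-regular $G$ use the stable sides. Taylor's formula gives the general case.

(b) Iterate until the unstable expansion is about $a^{-1/2}$. Both sides of the rectangle are then $\tO(a^{1/2})$. By \eqref{lin} and part (a) for $F^u$, the identity holds at that time with error $\tO(a)$. Pulling back multiplies the error by $\tO(a^{1/2})$.

(c) Integrate $dZ=\sv\,dX+\sw\,dY$ along the four strong sides. We have $\sv,\sw=\tO(\sigma)$. Moreover, $dY/dX=\tO(\sigma)$ on unstable sides and $dX/dY=\tO(\sigma)$ on stable sides. By (a), the values of $\sv$ at corresponding points of the unstable sides differ by $\sv(p')+\tO(\sigma^2)$. The values of $\sw$ on the stable sides differ by $\sw(q)+\tO(\sigma^2)$. This gives the formula.

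(d) Let $H_j=H_{f^{-j}q\to f^{-j}p}$, and define $H'_j$ in the same way from $q',p'$. Evaluating $D=D^u$ at the $j$-th preimages, we have
\[
H_{j-1}-I=\big(D_p(H_j-I)+D_p-D_q\big)D_q^{-1}.
\]
The sides of the $j$-th preimage of the rectangle have bounds $a_j,b_j$ with $a_jb_j\lesssim\sigma^2$. Subtracting the primed identity and using (a) for $D$, we get
\[
H_{j-1}-H'_{j-1}=D_p(H_j-H_j')D_q^{-1}+\tO(\sigma^2).
\]
After $O(\log\lambda)$ steps we reach $b_j\approx1$ and $a_j\lesssim\sigma^2$, where $H_j-H_j'=\tO(\sigma^2)$. Near-conformality then gives $H_{q'\to p'}=H_{q\to p}+\tO(\sigma^2)$. Forward iteration gives in the same way $H_{q''\to q'}=H_{p\to p'}+\tO(\sigma^2)$. All these matrices are $I+\tO(\sigma)$, so they commute up to $\tO(\sigma^2)$.

(e) Write $W^{cs}(q)=\{X=\eta(Y,Z)\}$. By (S3) and interpolation, $\eta$ and its first two derivatives are $\tO(\sigma)$. The upper left entry of $H_{p\to p'}$ equals $1$ by adaptedness. So the first coordinate of (b), with $b=1$, gives $\eta(Y,0)=x+\tO(\sigma^{3/2})$ on an interval of fixed length. By interpolation, $\eta_Y=\tO(\sigma^{3/2})$ wherever $Z=\tO(\sigma^2)$. In particular $X(q')=x+\tO(\sigma^{5/2})$.

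The factor $H_{q'\to p'}$ contributes $-\int_{p'}^{q'}\sk\,dX$ to $\log P_{11}$. By (a), this equals
\[
-\int_p^q\sk\,dX-x\big(\sk(p')-\sk(p)\big)+\tO(\sigma^{5/2}).
\]

For $H_{q''\to q'}$, first trivialize $E^u$ by $d(X-\eta)$ instead of $dX$. The logarithm of the holonomy is then $\int_{q''}^{q'}\varkappa\,dY$, where the connection coefficient $\varkappa$ is $s$-regular, for the same reason that $\sk$ is $u$-regular. By adaptedness, $\varkappa$ vanishes on $W^{cs}(p)$. So on $W^{cs}(q)$ both $\varkappa$ and its leafwise derivative are $\tO(\sigma)$, and the integral is $\varkappa(q)y+\tO(\sigma^3)$.

It remains to change trivialization. If $E^u$ is spanned by $(1,s_1,s_2)$, the two trivializations differ by the factor $1-\eta_Ys_1-\eta_Zs_2$. Here $s_1=\tO(\sigma)$ and $s_2=\sv+\tO(\sigma^2)$. By (a), the logarithm of this factor changes by $-\eta_Z(q)\sv(p')+\tO(\sigma^{5/2})$ between $q''$ and $q'$. Adding the contributions proves (e).
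\end{proof}

\subsection{Roughness of the templates}
\begin{lemma}\label{dich}
One of the following holds for $g$.
\begin{itemize}
\item[(N)] One of the templates $\gamma^u,\gamma^s$ is affine on no arc.
\item[(C)] $E^s\oplus E^u$ is a smooth contact structure, and each of the two extended templates is affine on no arc.
\end{itemize}
\end{lemma}
\begin{proof}
The strong foliations of a mixing Anosov flow are minimal \cite{Pl}. By \eqref{lin} and continuity, a template that is affine on one arc is therefore affine on all arcs. The first limit in \eqref{lim} also converges in $C^\infty$ near the base point in the whole space charted by $F$, to a uniformly smooth local diffeomorphism. So if a template is affine, the corresponding $F$ is uniformly $C^\infty$ along the leaves.

Suppose that (N) fails. Then $E^s\oplus E^u$ is uniformly smooth along $W^s$ and $W^u$, and by flow invariance along $W^{cu}$. Journ\'e's lemma \cite{Jo} says that uniform smoothness along two transverse foliations with uniformly smooth leaves implies smoothness. So the invariant $1$-form $\vartheta$ with kernel $E^s\oplus E^u$ is smooth. By ergodicity, $\vartheta\wedge d\vartheta$ vanishes everywhere or nowhere. In the first case the flow would be a suspension with constant roof \cite{Pl}, which is not mixing. So $\vartheta$ is a contact form.

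Suppose next that $\gamma^+$ is affine on an arc, so that $\sk$ is uniformly smooth along stable leaves. Take adapted flow-box coordinates, with $m=\varrho(X,Y)\,dX\,dY\,dZ$. Let $E^{cu}$ be spanned by $\partial_X+s_1\partial_Y$ and $\partial_Z$. The function $s_1$ is $C^1$ \cite{HK}. The affine measures are the conditionals of $m$, so
\[
\sk=-\partial_Ys_1-(\partial_X+s_1\partial_Y)\log\varrho .
\]
On the $Y$-axis this is a linear differential equation for $s_1$ with smooth coefficients. Thus $E^{cu}$ is uniformly smooth along $W^s$, and it is smooth by Journ\'e's lemma. By \cite{HK}, if one weak bundle of a volume-preserving $C^\infty$ Anosov flow in dimension three is $C^2$, then both are $C^\infty$. The whole splitting would then be smooth, contrary to (H). The extended unstable template is treated symmetrically.
\end{proof}

For a function $G$ and four points, write $\partial G=G(y_1)+G(y_2)-G(y_3)-G(y_4)$.

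\begin{lemma}\label{rough}
Let $\gamma$ be $\gamma^s$ or $\gamma^+$, and suppose that for $g$ it is affine on no arc. Consider a unit stable arc of $f$, with affine parameter $y$. Every large subset of it contains a large set $\mathcal Y$ with the following property. For fixed $\theta>0$ and any $\rho\le\lambda^{-\theta}$, the quadruples in $\mathcal Y^4$ with
\[
|\partial y|\le\rho,\qquad|\partial\gamma|\le\lambda^{-\theta}
\]
have measure at most $\rho\lambda^{-c(\theta)}$ for large $i$, where $c(\theta)>0$.
\end{lemma}
\begin{proof}
We may assume $\theta<1$. Write $\gamma=(y,G(y))$. For $\lambda^{-1}\le2^{-j}\le1$ and $|s|\le4$, \eqref{lin} gives
\begin{equation}\label{self}
G(y+2^{-j}s)=G(y)+2^{-j}\big(\beta_j(y)s+M_j(y)G_{y,j}(s)\big).
\end{equation}
Here $G_{y,j}$ is the template at a preimage of $y$, rescaled by a bounded factor. The matrix $2^{-j}M_j(y)$ is the block of the cocycle that acts on the coordinates other than $y$. The quantities $\beta_j$ and $M_j^{\pm1}$ are $\tO(1)$.

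For $g$, the matrices $(M_j^{-1}M_{j+l})^{\pm1}$ are bounded independently of $l$. Indeed, in adapted flow-box coordinates we have $\beta'=0$ and $\zeta'=1$ in \eqref{change}, and $\Lambda_n^u\Lambda_n^s$ is bounded above and below. So for $f_i$ these matrices are uniformly bounded for $l\le l_i$, where $l_i\to\infty$ slowly.

Classify the points $y$ by the positions of $M_{l_i}(y),M_{2l_i}(y),\dots$ in a net for a left-invariant metric on the linear group. There are $C^{(\log\lambda)/l_i}\lesssim1$ classes. Let $\mathcal Y$ be a large intersection of the given set with one class. Then $M_j(y)^{-1}M_j(y')$ is uniformly bounded for $y,y'\in\mathcal Y$ and all $j$.

Let $\mathcal Q\subset\mathcal Y^3$ be the set of triples for which some $y_4\in\mathcal Y$ gives $|\partial\gamma|\le\lambda^{-\theta}$. We claim that there is $\tau>0$ such that, for large $i$, every dyadic cube of side $2^{-j}\ge\lambda^{-\theta/2}$ has a dyadic subcube of relative side $\tau$ that misses $\mathcal Q$. Iterating the claim gives $|\mathcal Q|\le\lambda^{-c}$, and the lemma follows.

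If the claim fails, there is a sequence of such cubes in which $\mathcal Q$ becomes dense after rescaling. Apply \eqref{self} at the four points of one quadruple belonging to the cube, and multiply by $2^jM_j(y_1)^{-1}$. On the rescaled set $\mathcal Q$ we obtain
\[
G_1(s_1)+B_2G_2(s_2)-B_3G_3(s_3)-B_4G_4(s_1+s_2-s_3)=\ell(s_1,s_2,s_3)+o(1).
\]
The $G_l$ are equicontinuous, the matrices $B_l$ are bounded, and $\ell$ is affine, hence bounded too. In the limit this identity holds exactly on a cube, with $G_1$ a rescaled template of $g$. Translating $s_1$ and $s_3$ together by $h$ shows that $G_1(s_1+h)-G_1(s_1)$ does not depend on $s_1$. So $G_1$ is affine on an interval, a contradiction.
\end{proof}

\section{The high-frequency estimate}\label{Main}
\subsection{Graphs with small sumsets}
Let $N_\rho(\Gamma)$ be the least number of squares of side $\rho$ needed to cover $\Gamma\subset\R^2$. At a given resolution $\rho$, write $\Omega\prec\Gamma$ if $N_\rho(\Omega+\Gamma)\lesssim N_\rho(\Gamma)$. We use the following facts, in which inclusions hold up to the resolution. They remain true with a fixed rectangle in place of the square.
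\begin{itemize}
\item[(A1)] If $\Omega\prec\Gamma$, then $\Omega$ is covered by $\tO(1)$ translates of $\Gamma-\Gamma$. Suppose that $\Gamma\prec\Gamma$. Then the converse holds, the sets $\prec\Gamma$ are closed under boundedly many sums and differences, and $\Omega'\prec\Omega\prec\Gamma$ implies $\Omega'\prec\Gamma$.
\item[(A2)] If $\Omega\prec\Gamma$ and $N_\rho(\Omega)\approx N_\rho(\Gamma)$, then $\Gamma\prec\Omega$ and $\Gamma\prec\Gamma$. Moreover, $N_\rho(\Gamma\cap(z-\Omega))\approx N_\rho(\Gamma)$ for some $z$.
\item[(A3)] If $\rho\le\rho'$ and $\mathcal B$ is a ball of radius $\rho'$, then $N_\rho(\Omega\cap\mathcal B)\,N_{\rho'}(\Gamma)\le CN_\rho(\Omega+\Gamma)$.
\item[(A4)] Suppose a $\rho$-separated set $\Gamma$ has $\gtrsim|\Gamma|^3$ quadruples with $z_1+z_2-z_3-z_4=\tO(\rho)$. Then it has a large subset $\Gamma'$ with $\Gamma'\prec\Gamma'$.
\end{itemize}
After rounding to a lattice, (A1) and (A2) follow from Ruzsa's covering lemma, the Pl\"unnecke--Ruzsa inequalities and pigeonholing, and (A4) is the Balog--Szemer\'edi--Gowers theorem; see \cite{TV}. For (A3), translate $\Omega\cap\mathcal B$ by well-separated points of $\Gamma$.

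A \emph{$\rho$-graph} is a set $\Gamma\subset\R^2$ of diameter $\tO(1)$ with $N_\rho(\Gamma)\approx1/\rho$, such that any two of its points $(x,w),(x',w')$ satisfy $|w-w'|\lesssim|x-x'|+\rho$.

\begin{lemma}\label{ring}
Let $\rho$ be a fixed negative power of $\lambda$, and let $\Gamma,\Gamma'$ be $\rho$-graphs. Let $\mathcal A$ be a set of lower triangular matrices of norm $\tO(1)$ whose upper left entries meet $\gtrsim1/\rho$ intervals of a $\rho$-grid. If $T\Gamma\prec\Gamma'$ for all $T\in\mathcal A$, then $\Gamma'$ contains a $\rho$-graph that lies within $\tO(\rho^{1/4})$ of a line.
\end{lemma}
\begin{proof}
Write $T=\left(\begin{smallmatrix}a&0\\ b&d\end{smallmatrix}\right)$. We may assume that $|a|\approx1$, so that $T\Gamma$ is a $\rho$-graph. By (A2), it suffices to find the required subset in one of the sets $T\Gamma$, or in $\Gamma$. If $|d|\le\rho^{1/4}$ for some $T$, then $T\Gamma$ itself will do. Otherwise we may assume, by pigeonholing, that all $|d|$ are comparable.

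Fix $T_0\in\mathcal A$. Then $T\Gamma\prec T_0\Gamma$. These two sets lie in strips of width $\tO(|d_0|)$, with slopes $b/a$ and $b_0/a_0$. By (A2) the slopes differ by $\tO(|d_0|)$. Hence $B=T_0^{-1}T$ satisfies
\begin{equation}\label{R}
\|B\|\lesssim1,\qquad B\Gamma\prec\Gamma\ \text{ at the resolution }\rho\times\rho^{3/4}.
\end{equation}
Lower triangular matrices of norm $\tO(1)$ preserve this rectangle up to a factor $\tO(1)$. By (A1), property \eqref{R} is therefore stable under boundedly many sums, differences and products.

Let $a,a'$ be independent and uniform on the $\rho$-neighbourhood of the set of upper left entries of the matrices $B$. Their densities are $\tO(1)$. By Plancherel's theorem, the characteristic function of $aa'$ is $\tO(|\xi|^{-1/2})$. Now add four independent copies of $aa'$ and subtract four more. The result has a positive definite density with Lipschitz constant $\tO(1)$. The maximum of this density is attained at $0$ and is $\gtrsim1$, so the density is positive on some $[0,t_0]$ with $t_0\approx1$. Thus for \emph{every} $t\in[0,t_0]$ there is a lower triangular $B_t$ that satisfies \eqref{R} and has upper left entry $t+\tO(\rho)$.

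Let $E=B_{t+t'}-B_t-B_{t'}$. The set $E\Gamma$ lies in a vertical strip of width $\tO(\rho)$, and $\Gamma$ meets $\gtrsim1/\rho$ such strips. Since $E\Gamma\prec\Gamma$, the set $E\Gamma$ is covered by $\tO(1)$ rectangles. If $\|E\|\ge\rho^{1/2}$ for some $t,t'$, the preimage in $\Gamma$ of one of these rectangles is the required subset.

Otherwise put $B_*=B_{t_0}/t_0$ and $E_t=B_t-tB_*$. Then $\|E_{2t}-2E_t\|\le\rho^{1/2}$ for $t\le t_0/2$, and $\|E_t+E_{t_0-t}\|\le\rho^{1/2}$ for all $t$. It follows that $\sup_t\|E_t\|\le3\rho^{1/2}$.

Replace $\Gamma$ by a maximal $\rho$-separated subset. By \eqref{R} and (A1), for each $t$ a large set of pairs $z,z'\in\Gamma$ has $tB_*(z-z')$ within $\tO(\rho^{1/2})$ of $2\Gamma-2\Gamma$. By Fubini's theorem there is a vector $e=B_*(z-z')$, with first coordinate of size $\approx1$, for which this holds for a large set of $t$. Let $\Omega$ be a maximal $\rho^{1/2}$-separated set of the corresponding points $te$, so that $|\Omega|\approx\rho^{-1/2}$.

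Some ball of radius $\rho^{1/2}$ contains $\gtrsim\rho^{-1/2}$ points of $\Gamma$. So (A1) and (A3) give $N_{\rho^{1/2}}(\Omega+\Gamma)\lesssim\rho^{-1/2}$. One square of side $\rho^{1/2}$ therefore contains the sums of $\gtrsim1/\rho$ pairs in $\Omega\times\Gamma$. The points of $\Gamma$ occurring in these pairs form a $\rho$-graph within $O(\rho^{1/2})$ of a line.
\end{proof}

\subsection{Weights}
Fix $\alpha$ and $B$, and let $B'=100B/\alpha$. Choose $K$ so that $\Lambda_n^u\ge\lambda^{2B'}$ for $n=\lceil K\log\lambda\rceil$ and all $f$ near $g$. Suppose that Proposition \ref{HF} fails for this $K$. We obtain sequences $f\to g$, $\lambda\to\infty$ and $r\to\infty$, where all constants depending on $r$ may be taken $\tO(1)$. We also obtain $\varphi,\psi$ as in the proposition such that
\[
\Big|\int\psi\cdot\varphi\circ f^n\,dm\Big|\gtrsim\|\varphi\|_2\|\psi\|_2,\qquad\|\varphi\|_2,\|\psi\|_2\gtrsim\lambda^{-2B}.
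\]
By the second bound, additive errors $O(\lambda^{-50B})$ are negligible, and we omit them.

A \emph{weight} is a product $\om$ of boundedly many functions $\chi\circ f^j$ with $0\le j\le n$, $0\le\chi\le1$ and $\|\chi\|_{C^{1/2}}\le\lambda^{1/20}$. We call a weight $\om$ \emph{active}, and a set $E$ \emph{heavy}, if respectively
\[
\Big|\int\om\,\psi\cdot\varphi\circ f^n\,dm\Big|\gtrsim\|\varphi\|_2\|\psi\|_2,\qquad\int_E|\psi\cdot\varphi\circ f^n|\,dm\gtrsim\|\varphi\|_2\|\psi\|_2 .
\]
The weight $1$ is active, and the support of an active weight is heavy. A \emph{refinement} of $\om$ is its product with another weight. If an active weight is split by a partition of unity with $\tO(1)$ elements, then one of the resulting refinements is active.

Put $R=\lambda^{1/1000}$. From now on, $s$ and $t$ range over the multiples of $1/20$ in $[-2000,2000]$. After a refinement, we may assume that there are integers $n_t$ such that
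\[
\Lambda^u_{n_t}\approx\lambda^{B'}R^t\quad\text{on }\supp\om .
\]
To see this, cut $[0,n]$ into boundedly many blocks. Take them so short that the logarithm of the expansion over any part of a block has $C^{1/2}$ norm at most $\lambda^{1/30}$ as a function of the block's initial point. Partitions of unity with $O(\log\lambda)$ elements fix, up to $O(1)$, first the logarithm of the expansion over each block, and then the time within a block at which a given expansion is reached.

For $p\in\supp\om$, let $U_t(p)$ and $S_t(p)$ be the preimages under $f^{n_t}$ of the unstable and stable arcs of radius $1$ around $f^{n_t}p$. To work \emph{at time $n_s$} means to apply $f^{n_s}$ to all points and sets. At that time,
\[
|U_t(p)|\approx R^{s-t}\ \text{ for } s\le t,\qquad|S_t(p)|\approx R^{t-s}\ \text{ for } s\ge t .
\]
By the choice of $B'$, the function $\psi$ is constant on $U_t(p)$ and $\varphi\circ f^n$ is constant on $S_t(p)$, up to negligible errors.

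\begin{lemma}\label{heavy}
Let $E\subset\supp\om$ and fix $\theta>0$. If $E$ has relative length at most $\lambda^{-\theta}$ in $U_t(p)$ for all $p\in E$, then $E$ is not heavy. Consequently, every heavy $E\subset\supp\om$ has a heavy subset of points $p$ such that $E$ is large in $U_t(p)$. The same holds for $S_t$.
\end{lemma}
\begin{proof}
At time $n_t$, the set $E$ has relative length $\tO(\lambda^{-\theta})$ in every unstable arc of length $1$. Absolute continuity and the constancy of $\psi$ give $\int_E\psi^2\,dm\lesssim\lambda^{-\theta}\|\psi\|_2^2$. The first claim follows from the Cauchy--Schwarz inequality. For the second, let $\theta\to0$ slowly. For $S_t$ use $\varphi\circ f^n$ in place of $\psi$.
\end{proof}

Fix $s$ and $b\in\{7,1/20\}$, and put $\sigma=\lambda^{-1/2}R^b$. We call $p\in\supp\om$ \emph{$(s,b)$-resonant} if the following holds at time $n_s$, in coordinates centered at $p$. For some $\xi$ with $|\xi|\approx\lambda$, the integral operator with kernel
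\begin{equation}\label{kernel}
e^{i\xi(X(q)\sv(p')-Y(p')\sw(q))},\qquad q\in U_{s+500-b}(p)\cap\supp\om,\quad p'\in S_{s-500+b}(p)\cap\supp\om,
\end{equation}
has norm $\gtrsim\sigma$ on $L^2$ of arclength. Both arcs have length $\approx\sigma$, so this says that there is no power gain over the trivial bound.

\begin{lemma}\label{box}
If $\om$ is active, then there is a heavy set of $(s,b)$-resonant points.
\end{lemma}
\begin{proof}
Work at time $n_s$. Write $\om$, $\varphi$ and $\psi$ for $\om\circ f^{-n_s}$, $\varphi\circ f^{n-n_s}$ and the density of $f_*^{n_s}(\psi m)$. This changes the $L^2$ norms by factors $\approx1$.

Let $\ell=\lambda^{-3/4}$. Cover $M$ by boxes with sides $\sigma',\sigma',\ell$ along $E^u,E^s,E^c$, where $\sigma'\approx\sigma$ is small enough for the arcs in \eqref{kernel} to cross the boxes. Since $\sigma^2\le\lambda^{-1/5}\ell$, neighbouring boxes are comparable. We can thus arrange that fixed enlargements of the boxes have bounded overlap, and take a partition of unity that is uniformly smooth at the scale of the boxes.

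Fix a box, a point $p$ in it with $\om(p)\ge\lambda^{-1/20}$, and coordinates centered at $p$. For $q$ in the enlarged box, define four numbers.
\begin{itemize}
\item $x$ is the $X$-coordinate of $W^{cs}(q)\cap W^u(p)$, and $y$ is the $Y$-coordinate of $W^{cu}(q)\cap W^s(p)$.
\item $z$ is the $Z$-coordinate of the point of $W^c(p)$ reached from $q$ along $W^u$ and then $W^s$. The number $z'$ is defined with the opposite order.
\end{itemize}
Then $(x,y,z)=(X,Y,Z)+\tO(\sigma^2)$. We make three approximations.

\emph{The weight.} Write $\om=\om_+\om_-$, where $\om_+$ collects the factors with $j\ge n_s$. Points of the box on one $cs$-plaque stay $\tO(\sigma)$-close in the future, and points on one $cu$-plaque do so in the past. Hence
\[
\om(q)=\om_+(x)\om_-(y)+O(\lambda^{-1/6}),
\]
where the two factors are evaluated on $W^u(p)$ and $W^s(p)$. We discard those $x$ and $y$ for which the factor is below $\lambda^{-1/20}$. Since $\om_\pm(p)\ge\lambda^{-1/20}$, the remaining points of $W^u(p)$ and $W^s(p)$ lie in $\supp\om$.

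\emph{The measure.} Take a grid in $(x,y)$ of mesh $\lambda^{-C}$, so fine that the integrands are constant across its cells up to negligible errors. The width of the slab between two consecutive $cs$-plaques is constant in the box up to a factor $1+\tO(\sigma^{1/2})$. This follows by iterating forward until the width is $\sigma^{1/2}$ and using the distortion bound. The same holds for $cu$-plaques. The cells therefore meet each plane $Z=\mathrm{const}$ in nearly equal, nearly square regions. Also $dz/dZ=1+\tO(\sigma)$ on center leaves. So $m$ may be replaced by a constant multiple of $dx\,dy\,dz$, with relative error $O(\lambda^{-1/5})$.

\emph{The observables.} We have $\psi=\psi_0(y,z)(1+\tO(\sigma))$ and $\varphi=\varphi_0(x,z')$. Cut off $\varphi_0(x,\cdot)$ smoothly at scale $\ell$. By the oscillation assumption, its Fourier transform is at most $\lambda^{r+3}|\xi|^{-r}$, and also at most $\lambda^{3-r}(|\xi|+1/\ell)^r$. Since $r\to\infty$, only frequencies $|\xi|\approx\lambda$ matter. In particular $\|\partial_z\varphi_0\|_2\lesssim\lambda\|\varphi_0\|_2$. The map $z\mapsto z'$ has derivative $1+\tO(\sigma)$. So by Lemma \ref{rect}(c),
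\[
z'=z+x\,\sv(y)-y\,\sw(x)+\tO(\sigma\ell).
\]
Dropping the error term changes $\varphi_0$ by $\tO(\lambda\sigma\ell)\le\lambda^{-1/5}$ times its $L^2$ norm.

Expand the cutoff function of the box in a Fourier series, which writes it as a rapidly convergent sum of products of functions of $x$, $y$ and $z$. Then apply Plancherel's theorem in $z$. Let $\mathcal N$ be the supremum of the norms of \eqref{kernel} over the relevant $\xi$. The contribution of the box is
\[
\lesssim(\mathcal N/\sigma+\lambda^{-1/20})\,\|\varphi\|_{L^2(\mathcal B)}\|\psi\|_{L^2(\mathcal B)},
\]
where $\mathcal B$ is the enlarged box.

The boxes that contain such a point $p$ with $\mathcal N\le\lambda^{-\theta}\sigma$ thus contribute in total $\tO(\lambda^{-\theta}+\lambda^{-1/20})\|\varphi\|_2\|\psi\|_2$. In the other boxes, every point with $\om\ge\lambda^{-1/20}$ has $\mathcal N>\lambda^{-\theta}\sigma$. Letting $\theta\to0$ slowly finishes the proof.
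\end{proof}

Let $\Gamma_t^u(p)$ be the image of $U_t(p)\cap\supp\om$ under the template $\gamma^u_p$ at time $n_t$. Define $\Gamma_t^s(p)$ in the same way. By \eqref{lin}, passing to another time changes these sets by a lower triangular map that is conformal up to $\tO(1)$. We call a planar set $\Gamma$
\begin{itemize}
\item \emph{additive} if $N_\rho(\Gamma+\Gamma)\lesssim1/\rho$ for $\rho=R^{-14}$;
\item \emph{straight} if it lies within $\tO(R^{-1/5})$ of a line.
\end{itemize}
The next lemma spreads either property from one arc to all arcs. In it, $\rho=R^{-14}$ for the first property and $\rho=R^{-1}$ for the second.

\begin{lemma}\label{refine}
Fix $|t|\le600$, one of the two properties, and an active weight. Suppose that for every active refinement, along every subsequence, some $\Gamma_t^u(p)$ contains a $\rho$-graph with the property. Then there is an active refinement for which every $\Gamma_t^u(p)$ has the property. The same holds for $\Gamma_t^s$.
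\end{lemma}
\begin{proof}
Work at time $n_{t-20}$. The arcs $U_t(p)$ have length $\approx R^{-20}$, and their templates agree with the increments of $F^u$ up to $\tO(R^{-40})$. Take unstable arcs $I$ of length $\approx R^{-20}$ through $R^{-40}$-nets of transversal discs. We can arrange that their $r_0$-neighbourhoods cover $M$, where $r_0\approx R^{-40}$, and that each $U_t(p)$ comes $2r_0$-close to only $\tO(1)$ of them. Colour them with $\tO(1)$ colours so that no $U_t(p)$ comes that close to two arcs of the same colour.

Fix a small $\theta>0$, and divide each $I$ into intervals of relative length $\rho$. As long as possible, remove a union of a proportion at least $\lambda^{-\theta}$ of all these intervals, over which the rescaled template has the property with $\lambda^\theta$ in place of $\lambda^{o(1)}$. This produces at most $\lambda^\theta$ numbered pieces and a remainder.

Take a partition of unity indexed by the colour and by the number of the piece, counting the remainder as one more piece. Each function is supported in the $2r_0$-neighbourhood of the corresponding sets. The Lipschitz constants can be kept below $\lambda^{1/20}$.

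If a remainder function gave an active refinement, the hypothesis would provide a further piece to remove. So the remainder functions, whose number is $\tO(1)$, contribute at most $\lambda^{-c(\theta)}\|\varphi\|_2\|\psi\|_2$ for some $c(\theta)>0$. Let $\theta\to0$ slowly. Then one of the other $\tO(1)$ functions gives an active refinement. Its support meets each $U_t(p)$ only near a single piece, so $\Gamma_t^u(p)$ has the property.
\end{proof}

\subsection{From additive to straight}
We will use the following consequence of the Cauchy--Schwarz inequality. If $\gamma^s(\mathcal Y)$ is additive and $\mathcal Y$ is large, then
\begin{equation}\label{energy}
\big|\{(y_1,\dots,y_4)\in\mathcal Y^4:\ |\partial\gamma^s|\le R^{-14}\}\big|\gtrsim R^{-14}.
\end{equation}

\begin{lemma}\label{key}
Assume case (C) of Lemma \ref{dich}. Let $\om$ be active, and suppose that all $\Gamma_{s+2}^u(p)$ and all $\Gamma_{s-2}^s(p)$ are additive. Then some $\Gamma_{s+15}^u(p)$ contains a straight $R^{-1}$-graph.
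\end{lemma}
\begin{proof}
Work at time $n_s$, and put $S=\supp\om$ and
\[
\sigma=R^{-2},\qquad h=R^{-11},\qquad\varrho=\sigma^{5/2}h=R^{-16}.
\]
Unless stated otherwise, $\prec$ refers to the resolution $\varrho$, and subsets of unstable leaves are replaced by the sets of intervals of a $\varrho$-grid that they meet. We shall find four rectangles whose center gaps $\Delta$ cancel while their holonomies $P$ do not.

\emph{Step 1: a family of leaves.} Apply Lemma \ref{heavy} three times. We get an arc $S_{s-2}(\cdot)$ and a large set $\mathcal Y\subset S$ of points $p'$ on it such that $S$ is large in both $U_{s+2}(p')$ and $U_{s+11}(p')$. These arcs have lengths $\approx\sigma$ and $\approx h$.

Identify the leaves $W^u(p')$ with one another by $cs$-holonomy. By the Cauchy--Schwarz inequality, we can shrink $\mathcal Y$ to a large subset and choose $p\in\mathcal Y$ with the following property: for every $p'\in\mathcal Y$, the sets $S\cap U_{s+11}(p')$ and $S\cap U_{s+11}(p)$ have large intersection. Take adapted coordinates centered at $p$, and put
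\[
\Gamma=\gamma_p^u\big(S\cap U_{s+11}(p)\big),\qquad G_{p'}=H_{p'\to p}\,\gamma_{p'}^u\big(S\cap U_{s+2}(p')\big).
\]
Then $N_\varrho(\Gamma)\approx h/\varrho$ and $G_{p'}\prec G_{p'}$. Since $N_h(G_{p'})\approx\sigma/h$, facts (A1) and (A3) show that any part of $G_{p'}+G_{p'}$ of diameter $\tO(h)$ has $N_\varrho\lesssim h/\varrho$. For $p'=p$ this gives $\Gamma\prec\Gamma$. By Lemma \ref{rect}(b) and $h^{3/2}\le\varrho$, each $G_{p'}$ contains a large part of $\Gamma$, up to $\tO(\varrho)$. By transitivity in (A1),
\begin{equation}\label{local}
\Omega\prec\Gamma\quad\text{whenever }p'\in\mathcal Y\text{ and }\Omega\subset G_{p'}\text{ has diameter }\tO(h).
\end{equation}

\emph{Step 2: four leaves.} Shrink $\mathcal Y$ as in Lemma \ref{rough}, applied to $\gamma^+$ at time $n_{s-2}$. For a grid point $q\in W^u(p)$, let $\mathcal Y_q$ be the set of $p'\in\mathcal Y$ for which $q$ corresponds to a point of $S\cap U_{s+2}(p')$. By Fubini's theorem, $\mathcal Y_q$ is large for a large set of $q$ in an arc of length $\approx\sigma$.

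Apply \eqref{energy} to these sets $\mathcal Y_q$, and Lemma \ref{rough} with $\theta\to0$ slowly. At time $n_{s-2}$, the quadruples in $\mathcal Y_q$ with $|\partial\gamma^s|\le R^{-14}$ and $|\partial\gamma^+|\gtrsim1$ then have measure $\gtrsim R^{-14}$. All quadruples with $|\partial y|\le R^{-14}$ together have measure $O(R^{-14})$. Hence one such quadruple $p_1,\dots,p_4$ lies in $\mathcal Y_q$ for all $q$ in a large set $\mathcal X$. Returning to time $n_s$ and using \eqref{lin}, this quadruple satisfies
\begin{equation}\label{quad}
\partial Y=\tO(\sigma^2),\qquad\partial\sv=\tO(\sigma^2),\qquad|\partial\sk|\approx\sigma .
\end{equation}

\emph{Step 3: linear maps.} Divide $W^u(p)$ into arcs of length $h$. For $\gtrsim\sigma/h$ of these arcs, the intersection $\mathcal X_0$ with $\mathcal X$ is large in the arc. Fix such an arc, with midpoint $q$, and put $x=X(q)$. Let $q_j',q_j'',\Delta_j,P_j$ be the data of Lemma \ref{rect} for the points $p$, $q$ and $p'=p_j$.

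For $\zeta\in\mathcal X_0$, move $q$ along its center leaf, and move $\zeta$ along its own center leaf so that the two points stay on a common unstable leaf. As a function of the $Z$-displacement of $q$, the difference $F^u(\zeta)-F^u(q)$ is uniformly smooth by (S2), and it is $\tO(h)$ by (S3). By interpolation, its first two derivatives are $\tO(h)$ as well. Let $\Phi_0(\zeta)$ and $\Phi_1(\zeta)$ be its value and its derivative at $0$.

When $q$ has moved to $q_j''$, the template based at $q_j''$ takes at the moved point $\zeta$ the value
\[
\Phi_0(\zeta)+\Delta_j\Phi_1(\zeta)+\tO(\sigma^4h+h^2).
\]
Apply Lemma \ref{rect}(b) to pass from $q_j''$ to $q_j'$, and then \eqref{lin} to pass from $q_j'$ to $p_j$. Since $P_j=I+\tO(\sigma)$ and $\Delta_j=\tO(\sigma^2)$, we find that the set
\[
\Omega_j=\{P_j\Phi_0(\zeta)+\Delta_j\Phi_1(\zeta):\ \zeta\in\mathcal X_0\}
\]
lies within $\tO(\varrho)$ of a translate of $G_{p_j}$. By \eqref{local}, $\Omega_j\prec\Gamma$.

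Put $T=P_1+P_2-P_3-P_4$. Lemma \ref{rect}(c)--(e) and \eqref{quad} give
\begin{equation}\label{TT}
\Delta_1+\Delta_2-\Delta_3-\Delta_4=\tO(\sigma^3),\qquad\|T\|\lesssim\sigma^2,\qquad T_{11}=-x\,\partial\sk+\tO(\sigma^{5/2}).
\end{equation}
So the unknown function $\Phi_1$ cancels, and $T\Phi_0(\mathcal X_0)$ lies within $\varrho$ of $\Omega_1+\Omega_2-\Omega_3-\Omega_4$. By (A1), $T\Phi_0(\mathcal X_0)\prec\Gamma$.

We now replace $\Phi_0(\mathcal X_0)$ by $\Gamma$. By (A1) and (A3), the relation $\Omega_1\prec\Gamma$ also holds at the coarser resolution $h/R$. At that resolution $\Omega_1$ coincides with $\Phi_0(\mathcal X_0)$, and both this set and $\Gamma$ have covering number $\approx R$. By (A2) and (A1), $\Gamma$ is covered up to $h/R$ by $\tO(1)$ translates of $\Phi_0(\mathcal X_0)-\Phi_0(\mathcal X_0)$. Apply $T$ and note that $\|T\|h/R\lesssim\varrho$. We obtain $T\Gamma\prec\Gamma$.

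\emph{Step 4: conclusion.} By pigeonholing, choose an arc $U_{s+15}(\cdot)$, of length $\approx\sigma^2h$, such that the part $\Gamma'$ of $\Gamma$ over it has $N_\varrho(\Gamma')\approx R$. By (A3) and (A1),
\[
N_\varrho(T\Gamma+\Gamma')\,N_{\sigma^2h}(\Gamma)\lesssim N_\varrho(T\Gamma+\Gamma'+\Gamma)\lesssim h/\varrho .
\]
Since $N_{\sigma^2h}(\Gamma)\approx\sigma^{-2}$, this gives $N_\varrho(T\Gamma+\Gamma')\lesssim R$.

Now let the arc in Step 3 vary. By \eqref{quad} and \eqref{TT}, the upper left entries of the matrices $T/\sigma^2$ meet $\gtrsim R$ intervals of an $R^{-1}$-grid. Lemma \ref{ring}, with $\rho=R^{-1}$, applies to these matrices and to the graphs $\Gamma/h$ and $\Gamma'/(\sigma^2h)$. It gives the required straight subset.
\end{proof}

\subsection{Proof of Proposition \ref{HF}}
\emph{Step 1: the sets are additive.} Let $\om$ be active and $|t|\le600$. By Lemma \ref{box} there is a $(t-493,7)$-resonant point $p$. After rescaling by $\sigma$, the kernel \eqref{kernel} becomes $e^{i\Theta(xv(y)-yw(x))}$ with $|\Theta|\approx R^{14}$, and the operator has norm $\gtrsim1$.

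The adjoint operator maps $L^2$ to $L^\infty$ with norm $\tO(1)$. So there is a function $a(x)$, with $|a|\le1$ and supported in $\supp\om$, whose image has $L^2$ norm $\gtrsim1$. Put $a_y=a\,e^{-i\Theta yw}$. The image of $a$ at $y$ is a value of the Fourier transform $\widehat{a_y}$. Since the support of $a_y$ has length $\tO(1)$, we have $\|\widehat{a_y}\|_\infty\lesssim\|\widehat{a_y}\|_4$.

Choose $\chi\ge0$, of integral $\tO(1)$, that is at least $1$ on the range of $y$ and whose Fourier transform is supported in $[-1,1]$. Then
\[
1\lesssim\int\chi(y)\|\widehat{a_y}\|_4^4\,dy\lesssim\int_{x_1+x_2=x_3+x_4}|\widehat\chi(\Theta\,\partial w)|\prod_{j=1}^4|a(x_j)|\,dx_1\,dx_2\,dx_3 .
\]
Hence an $R^{-14}$-net of $\Gamma_t^u(p)$ has $\gtrsim R^{42}$ quadruples as in (A4). So $\Gamma_t^u(p)$ contains an additive $R^{-14}$-graph. The same argument works for $\Gamma^s_t$. After finitely many applications of Lemma \ref{refine}, we have an active weight for which all $\Gamma_t^u(p)$ and $\Gamma_t^s(p)$ with $|t|\le600$ are additive.

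\emph{Step 2: case (N).} Suppose, by symmetry, that $\gamma^s$ is affine on no arc. By Lemma \ref{heavy}, $\supp\om$ is large in some $S_0(p)$. Then Lemma \ref{rough} contradicts \eqref{energy}.

\emph{Step 3: in case (C), the twisting vanishes.} Apply Lemmas \ref{key} and \ref{refine}, and their versions for $f^{-1}$. After finitely many refinements, all $\Gamma_t^u(p)$ and $\Gamma_t^s(p)$ with $|t|\le500$ are straight. By Lemmas \ref{box} and \ref{heavy}, there is a heavy set $E$ of $(0,1/20)$-resonant points $p$ such that $\supp\om$ is large in all the arcs $U_t(p)$ and $S_t(p)$ with $|t|\le500$.

Fix $p\in E$. Each $\Gamma_t^u(p)$ is close to a line through $0$ of slope $\tO(1)$. Transport these lines to time $n_0$ by the cocycle. Since $\supp\om$ is large in $U_{t+1/20}(p)\subset U_t(p)$, consecutive lines make an angle $\tO(R^{1/20-1/5})$. So all of them are within an angle $\tO(R^{-3/20})$ of one unit vector $e^u$. The stable lines give a unit vector $e^s$ in the same way.

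For $s=0$ and $b=1/20$, the rescaled kernel \eqref{kernel} is therefore
\[
e^{i\Theta xy}+\tO(R^{-1/20}),\qquad|\Theta|\approx R^{1/10}|\langle e^u,e^s\rangle| .
\]
Its norm is $\tO(|\Theta|^{-1/2}+R^{-1/20})$. Since $p$ is resonant, $\langle e^u,e^s\rangle=\tO(R^{-1/10})$.

Now work at any time $j$ with $n_0\le j\le n_{1/20}$. Let $q\in W^u(p)$ and $p'\in W^s(p)$ be points of $\supp\om$ within distance $1$ of $p$. They lie in $U_0(p)$ and $S_{1/20}(p)$ respectively. By straightness and the invariance of the pairing \eqref{pair},
\begin{equation}\label{flat}
\langle\gamma_p^u(q),\gamma_p^s(p')\rangle=\tO(R^{-1/10}).
\end{equation}

\emph{Step 4: contradiction with the contact structure.} Fix a large constant $L$, and then a small constant $\tau$. Suppose that $q\in W^u(p)$ and $p'\in W^s(p)$ are both at distance between $\tau/L$ and $\tau$ from $p$. For $g$, by \eqref{lin}, the left side of \eqref{flat} equals
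\[
X(q)Y(p')\,(\partial_Y\sv-\partial_X\sw)(p)+O(\tau^{5/2}).
\]
This is bounded away from zero, because $E^s\oplus E^u$ is a contact structure. By continuity, the same holds for $f_i$ when $i$ is large.

So for every $p\in E$ and every time $j\in[n_0,n_{1/20}]$, at least one of the two strong leaves of $p$ contains no point of $\supp\om$ at distance between $\tau/L$ and $\tau$ from $p$. Passing to a heavy subset of $E$, we may assume that this happens on the unstable leaf for at least half of the times $j$. The stable case is symmetric.

Consider the $4$-adic intervals in the affine parameter of an arc $U_0(\cdot)$. Since $L$ is large, bounded distortion turns each such time into a $4$-adic interval $I\ni p$ in which $\supp\om$ lies within $|I|/4$ of $p$. Then $\supp\om$ misses one of the four children of $I$. Each point of $E$ in the arc lies in at least $c\log\lambda$ distinct intervals of this kind, with $c>0$ fixed. Hence $E$ has relative length at most $C(3/4)^{c\log\lambda}$ in the arc. By Lemma \ref{heavy}, $E$ is not heavy. This contradiction proves Proposition \ref{HF}. \qed

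\section{Examples}\label{Ex}
\paragraph{Geodesic flows.} The geodesic flow of a closed negatively curved surface is a contact Anosov flow, so it is mixing and preserves a volume. By \cite{Gh}, its splitting is smooth only if the curvature is constant. Theorems \ref{T1}--\ref{T3} therefore apply to every metric of non-constant negative curvature. By rescaling time, they apply near $g^T$ for every $T>0$.

\paragraph{Non-contact flows.} The proof of Lemma \ref{dich} shows that a mixing volume-preserving Anosov flow in dimension three with smooth $E^s\oplus E^u$ is contact. So every such flow that is not contact satisfies (H), with no genericity assumption.

\paragraph{Periodic forcing.} Let $G$ generate a flow satisfying (H), and let $V_\epsilon(t,\cdot)$ be a smooth family of small vector fields of period $T_\epsilon$ in $t$, with $T_\epsilon$ close to a fixed $T>0$. The equation $\dot p=G(p)+V_\epsilon(t,p)$ defines a skew product over a circle rotation whose speed depends on $\epsilon$. Its period map is close to $g^T$, and in general it is dissipative and not isometric along the center. Our theorems give a unique physical measure for this map. They also give response of order $k$ in both the force and the period, at every sufficiently small force and not only at zero force.

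\begin{thebibliography}{99}
\bibitem{AB} J. F. Alves and W. Bahsoun, \emph{Linear response for skew-product maps with contracting fibres}, arXiv:2602.02317.
\bibitem{Ba} V. Baladi, \emph{Linear response, or else}, Proceedings of the ICM, Seoul, 2014.
\bibitem{BDV} C. Bonatti, L. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.
\bibitem{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem{BL} O. Butterley and C. Liverani, \emph{Smooth Anosov flows: correlation spectra and stability}, J. Mod. Dyn. 1 (2007).
\bibitem{Do} D. Dolgopyat, \emph{On differentiability of SRB states for partially hyperbolic systems}, Invent. Math. 155 (2004).
\bibitem{DH} D. Dragi\v cevi\'c and Y. Hafouta, \emph{Quenched and annealed linear response for some partially hyperbolic skew products}, arXiv:2604.20402.
\bibitem{DS} D. Dragi\v cevi\'c and J. Sedro, \emph{Statistical stability and linear response for random hyperbolic dynamics}, Ergodic Theory Dynam. Systems 43 (2023).
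\bibitem{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem{Gh} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
\bibitem{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem{HS} W. He and N. de Saxc\'e, \emph{Sum-product for real Lie groups}, J. Eur. Math. Soc. 23 (2021).
\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{HK} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).
\bibitem{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).
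\bibitem{Pl} J. Plante, \emph{Anosov flows}, Amer. J. Math. 94 (1972).
\bibitem{PSW} C. Pugh, M. Shub and A. Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997); \emph{H\"older foliations, revisited}, J. Mod. Dyn. 6 (2012).
\bibitem{Ru} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997).
\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{Ts} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018); arXiv:1601.00063.
\bibitem{TZ1} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\bibitem{TZ2} M. Tsujii and Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.
\bibitem{Zh} Z. Zhang, \emph{On the smooth dependence of SRB measures for partially hyperbolic systems}, Comm. Math. Phys. 358 (2018).
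\end{thebibliography}

\end{document}
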